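\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\br}{\mathbf{r}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Tuning modules and the moduli space of curves]{Tuning modules and wild quotient singularities: the moduli space of curves in positive characteristic}
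\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We compare the discrepancies of a non-linear wild quotient singularity with the differents of extensions of a local field. As an application, we prove that the coarse moduli space of smooth curves of genus $g\ge10^{6}$ has terminal singularities in every positive characteristic.
\end{abstract}

\section{Introduction}

The coarse moduli space $M_{g}$ of smooth curves is locally the quotient of a smooth deformation space by the automorphism group of a curve. Harris and Mumford \cite{HM} proved that over $\mathbb{C}$ its singularities are canonical for $g\ge4$. Their proof rests on the Reid--Tai criterion, which reduces the question to the eigenvalues of single automorphisms. In characteristic $p$, this criterion is available when the automorphism groups have order prime to $p$, for instance when $p>2g+1$.

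When $p$ is fixed and $g$ is large, $M_{g}$ has wild quotient singularities, and three difficulties appear. First, such singularities need not even be log canonical. Second, the question cannot be reduced to cyclic subgroups: Yamamoto \cite{Yam} found a quotient by $(\ZZ/3)^{2}$ which is not log canonical, although the quotients by all proper subgroups are canonical. Third, wild actions cannot in general be linearized.

Deciding when a wild quotient is terminal, canonical or log terminal is Problem 3.1 in Yasuda's list \cite{Y3}, where the non-linear case is singled out as much harder. There are answers for linear actions of cyclic $p$-groups \cite{Y2,TY} and for permutation actions \cite{Y4}. They do not apply to curves, which can carry non-abelian $p$-groups of automorphisms of order about $g^{2}$. We know of no published result showing that $M_{g}$ is log canonical for a fixed $p$ and all large $g$.

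We settle the question for large genus, in all characteristics at once. Let $M_{g,n}$ be the coarse moduli space of smooth $n$-pointed curves of genus $g$ over an algebraically closed field of characteristic $p>0$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $p$ be any prime, $g\ge10^{6}$ and $n\ge0$. Then $M_{g,n}$ has terminal singularities. Moreover, every divisor over $M_{g,n}$ centered in the locus of pointed curves with nontrivial automorphisms has discrepancy greater than
\[
\frac{g}{4000\log_{2}g}.
\]
\end{thm}

The proof does not classify automorphism groups, and uses only a polynomial bound on their order. It does not use resolution of singularities. An arc transversal to a divisor over $M_{g}$ gives a curve over $K=k((t))$ which acquires good reduction over a Galois extension $L$. The space of quadratic differentials of this curve contains two lattices. One is defined over $K$ and comes from the divisor. The other is defined over $L$ and comes from the smooth model. The discrepancy is the sum of their relative elementary divisors.

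If $\delta$ is the valuation of the different of $L/K$, we show that the negative elementary divisors contribute $O(\delta\log g)$ in absolute value, while the positive ones contribute at least a constant times $\delta g/\log g$. The second estimate is a statement about the Galois invariants of the second lattice, that is, about its tuning module in the sense of \cite{Y1,WY}.

The bound $10^{6}$ is an artifact of our estimates. We do not treat the boundary of $\overline{M}_{g}$, so the theorem does not by itself determine the Kodaira dimension of $M_{g}$ (see Remark \ref{rem:boundary}).

Section 2 treats tuning modules of arbitrary Galois-stable lattices. In Section 3 we show that the lattice of quadratic differentials of a curve is far from every lattice defined over $K$. Section 4 relates discrepancies to lattices for a general quotient of a smooth variety, and Section 5 proves the theorem.

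\subsection{Convention}

We fix an algebraically closed field $k$ of characteristic $p>0$, and put $K=k((t))$ and $\cO=k[[t]]$. The valuation $v$ on $\bar{K}$ is normalized by $v(t)=1$, and $\bar{\cO}$ is its valuation ring. Throughout, $L/K$ is a finite Galois extension with group $G$, degree $e$ and uniformizer $\varpi$. It is totally ramified, and the valuation of its different is
\[
\delta=v(dt/d\varpi)=\sum_{\sigma\ne1}v(\sigma\varpi-\varpi)
\]
(see \cite{Se}). If $G\ne1$, then $\delta\ge(e-1)/e\ge1/2$. For an $\cO_{L}$-module $M$ of finite length, we put $|M|:=\mathrm{length}(M)/e$.

\section{Tuning modules}

\subsection{Twisted lattices}

Let $H$ be a finite-dimensional $K$-vector space. The group $G$ acts on $H_{L}:=H\otimes_{K}L$ through $L$.

\begin{defn}
A \emph{twisted lattice} is a $G$-stable $\cO_{L}$-lattice $V\subset H_{L}$. For $0\ne x\in H_{L}$, we put $v_{V}(x):=\max\{v(c)\mid x\in cV\}$. For $\eta\ge0$, we put
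\[
V_{\eta}:=\{x\in H_{L}\mid v_{V}(x)\ge-\eta\},\qquad\Xi_{\eta}:=V_{\eta}\cap H.
\]
We call $\Xi_{\eta}=(V_{\eta})^{G}$ the \emph{tuning module} of $V_{\eta}$.
\end{defn}

\begin{example}
A representation $G\to\mathrm{GL}_{N}(\cO)$ gives a semilinear action on $V=\cO_{L}^{N}$. In this case $\Xi_{0}$ is the tuning submodule of \cite{Y1} and \cite[Definition 3.1]{WY}. For a permutation representation, $|V/\cO_{L}\Xi_{0}|$ is half the valuation of the discriminant of the associated \'etale algebra \cite[Theorem 4.8]{WY}. The lattices below come from non-linear actions, and we will estimate them rather than compute them.
\end{example}

Let $V$ be a twisted lattice and $\Lambda\subset H$ an $\cO$-lattice, and put $\Lambda_{L}:=\cO_{L}\Lambda$. Choose a basis $\lambda_{i}$ of $\Lambda_{L}$ and elements $c_{i}\in L$ such that the $c_{i}\lambda_{i}$ form a basis of $V$. We call the numbers $\epsilon_{i}:=v(c_{i})$ the \emph{elementary divisors} of $(\Lambda,V)$. Thus
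\begin{equation}\label{eq:norm}
v_{V}\Bigl(\sum x_{i}\lambda_{i}\Bigr)=\min_{i}\,(v(x_{i})-\epsilon_{i}).
\end{equation}

\begin{defn}
We put
\[
\bd(\Lambda,V):=\sum_{\epsilon_{i}>0}\epsilon_{i}=|\Lambda_{L}/(\Lambda_{L}\cap V)|,\qquad\br(\Lambda,V):=\sharp\{i\mid\epsilon_{i}<0\}.
\]
The latter is the minimal number of generators of $V/(\Lambda_{L}\cap V)$.

The \emph{spread} of linearly independent vectors $q_{1},\dots,q_{h}\in H$ is the difference between the largest and the smallest value of $v_{V}(\sum x_{j}q_{j})$, where the $x_{j}\in\cO_{L}$ satisfy $\min_{j}v(x_{j})=0$.
\end{defn}

\subsection{Approximate invariants}

To pass from $\Lambda$ to a tuning module, we need to count the elements of $\cO_{L}$ that are invariant modulo an ideal. By Ax's theorem \cite{Ax}, they are close to the perfect closure of $K$. We prove a quantitative statement of this kind.

\begin{lem}\label{lem:invariants}
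Let $\fa\subset\cO_{L}$ be a nonzero ideal and $m:=v(\fa)$. Then
\[
\dim_{k}(\cO_{L}/\fa)^{G}\le m+1+(2\delta+1)\log_{2}e.
\]
\end{lem}

\begin{proof}
The dimension is the number of values $y=v(x)<m$ taken by elements $x\in\cO_{L}$ with $\sigma x\equiv x\bmod\fa$ for all $\sigma\in G$. For such an $x$, put $\beta:=m-y>0$, so that $v(\sigma x/x-1)\ge\beta$.

The character $\sigma\mapsto\sigma\varpi/\varpi\bmod\varpi$ has order equal to the prime-to-$p$ part of $e$, and its $(ey)$-th power is trivial. Hence the denominator of $y$ is a power $p^{j}$ dividing $e$. There are at most $m+1$ values with $j=0$.

Suppose $j\ge1$. We claim that $p^{j}\beta\le2\delta$. Put $z:=x^{p^{j}}$. Then $v(z)$ is an integer prime to $p$, and $v(\sigma z-z)\ge v(z)+p^{j}\beta$. The trace maps the inverse different onto $\cO$, so there is $b\in L$ with $\Tr(b)=1$ and $v(b)\ge-\delta$. Put $z_{0}:=\Tr(bz)\in K$. We have
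\[
z_{0}-z=\sum_{\sigma}\sigma(b)(\sigma z-z),\qquad v(z_{0}-z)\ge v(z)+p^{j}\beta-\delta.
\]
Assume that $p^{j}\beta>2\delta$. Then $v(z_{0})=v(z)$ is prime to $p$, so $v(dz_{0}/dt)=v(z)-1$. On the other hand, $dz/dt=0$, and the operator $d/dt=(dt/d\varpi)^{-1}d/d\varpi$ lowers valuations by at most $\delta+1/e$. Therefore
\[
v(dz_{0}/dt)\ge v(z)+p^{j}\beta-2\delta-1/e>v(z)-1,
\]
a contradiction. This proves the claim.

So $y$ lies in $p^{-j}\ZZ\cap[m-2\delta p^{-j},m)$, a set with at most $2\delta+1$ elements. We conclude by summing over $1\le j\le\log_{2}e$.
\end{proof}

\subsection{Vectors of small spread}

\begin{prop}\label{prop:spread}
Suppose that $G\ne1$. Let $V\subset H_{L}$ be a twisted lattice and $\Lambda\subset H$ an $\cO$-lattice. If an integer $h$ satisfies
\[
1\le h\le\Bigl\lceil\dim H-\br(\Lambda,V)-(36+64\log_{2}e)\cdot\frac{\bd(\Lambda,V)}{\delta}\Bigr\rceil,
\]
then $H$ contains $h$ linearly independent vectors of spread less than $\delta/2$.
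\end{prop}

\begin{proof}
Write $\bd$ and $\br$ for the two invariants, and put $\eta:=\delta/4$. We first bound $l:=\dim_{k}\Lambda/(\Lambda\cap\Xi_{\eta})$. This quotient embeds in $M^{G}$, where
\[
M:=\Lambda_{L}/(\Lambda_{L}\cap V_{\eta}).
\]
By (\ref{eq:norm}), we have $|M|\le\bd$, and $M$ is generated by $s:=\sharp\{i\mid\epsilon_{i}>\eta\}\le4\bd/\delta$ elements. By Nakayama's lemma, we may choose these generators in the image of $\Lambda$, so that they are $G$-invariant. They define a $G$-stable filtration of $M$ whose successive quotients are equivariantly isomorphic to modules $\cO_{L}/\fa_{j}$, with $\sum_{j=1}^{s}v(\fa_{j})=|M|$. Taking invariants is left exact, and $1\le2\delta$. Hence Lemma \ref{lem:invariants} gives
\begin{equation}\label{eq:length}
l\le\bd+s(2\delta+4\delta\log_{2}e)\le(9+16\log_{2}e)\,\bd.
\end{equation}

Choose a basis $b_{j}$ of $\Lambda$ such that the vectors $q_{j}:=t^{m_{j}}b_{j}$ form a basis of $\Lambda\cap\Xi_{\eta}$. Since $\sum m_{j}=l$, at most $4l/\delta$ of the $m_{j}$ are at least $\eta$. We discard these indices. In
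\[
\Lambda/t\Lambda=\Lambda_{L}/\varpi\Lambda_{L},
\]
let $N$ be the span of the images of the $\lambda_{i}$ with $\epsilon_{i}<0$. It has dimension $\br$. After discarding at most $\br$ further indices, the images of the remaining $b_{j}$ are linearly independent modulo $N$. By (\ref{eq:length}), at least $h$ indices remain.

Let $x=\sum x_{j}q_{j}$ be a combination of the remaining vectors with $\min v(x_{j})=0$. Then $v_{V}(x)\ge-\eta$, because $q_{j}\in\Xi_{\eta}$. Write $x=cx'$ with $x'\in\Lambda_{L}\setminus\varpi\Lambda_{L}$. We have $v(c)=\min(v(x_{j})+m_{j})<\eta$. The reduction of $x'$ is not in $N$, so $x'$ has a unit coefficient at some $\lambda_{i}$ with $\epsilon_{i}\ge0$. By (\ref{eq:norm}), $v_{V}(x')\le0$. Thus $-\eta\le v_{V}(x)<\eta$, and the spread is less than $2\eta=\delta/2$.
\end{proof}

\section{Quadratic differentials}

In this section, $C$ is a smooth projective curve of genus $g\ge2$ over $K$ such that $C_{L}$ has a smooth model $\cC$ over $\cO_{L}$. The action of $G$ on $C_{L}$ extends to $\cC$. We assume that $G\ne1$ and that $G$ acts \emph{faithfully} on the special fiber $C_{0}$. We consider the twisted lattice
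\[
V:=H^{0}(\cC,\omega^{\otimes2})\subset H_{L},\qquad H:=H^{0}(C,\omega^{\otimes2}).
\]

\subsection{Quadrics through a curve}

The following bound goes back to Castelnuovo. We include a proof valid in every characteristic.

\begin{lem}\label{lem:quadrics}
Let $Z\subset\PP_{k}^{h-1}$ be an irreducible curve not contained in a hyperplane. Let $\bar{J}$ be a space of quadratic forms vanishing on $Z$, of codimension less than $3h-3$ in the space of all quadratic forms. Then $Z$ is an irreducible component of the zero set of $\bar{J}$.
\end{lem}

\begin{proof}
Otherwise the zero set contains an irreducible variety $Z'\supset Z$ of dimension $m\ge2$. At a smooth point of $Z'$, choose local coordinates which are affine linear functions on a chart of $\PP^{h-1}$, and order the monomials first by degree and then lexicographically. The exponents of the lowest terms of the affine linear functions form a set $A\subset\ZZ^{m}$. It has $h$ elements, as $Z'$ is not contained in a hyperplane, and it contains $0$ and the unit vectors.

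Freiman's lemma \cite[Lemma 5.13]{TV} implies that a finite set $A\subset\ZZ^{m}$ not contained in a line satisfies $\sharp(A+A)\ge3\sharp A-3$. So the restrictions of quadratic forms to $Z'$ span a space of dimension at least $3h-3$. This contradicts the hypothesis on $\bar{J}$.
\end{proof}

\subsection{A lower bound for the spread}

We will move $\varpi$ inside a disc of approximate roots of its minimal polynomial. Such discs are used to describe ramification in the work of Fontaine \cite{Fon} and of Abbes and Saito \cite{AS}. Here the connectedness of the disc will conflict with the finiteness of $\Aut(C_{0})$.

\begin{thm}\label{thm:rigid}
Any $h>(7g-4)/3$ linearly independent vectors of $H$ have spread greater than $\delta/2$.
\end{thm}

\begin{proof}
Let $q=(q_{1},\dots,q_{h})^{\mathsf{T}}$ be such vectors, with span $W\subset H$ and spread $c/e$. Suppose that $c/e\le\delta/2$. Let $w=(w_{1},\dots,w_{h})^{\mathsf{T}}$ be a basis of $V\cap W_{L}$. By the definition of the spread, for some integer $a$ we have
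\begin{equation}\label{eq:A}
\varpi^{a}w=Aq,\qquad A\in M_{h}(\cO_{L}),\qquad\varpi^{c}A^{-1}\in M_{h}(\cO_{L}).
\end{equation}

\emph{Step 1: the special fiber.} The reductions $\bar{w}_{j}\in H^{0}(C_{0},\omega^{\otimes2})$ are linearly independent. They map $C_{0}$ onto a curve $Z\subset\PP^{h-1}$ not contained in a hyperplane. We have $\deg Z\ge h-1>2g-2$, and the product of $\deg Z$ with the degree of the map is at most $4g-4$. Hence $C_{0}\to Z$ is birational.

Let $J$ be the module of quadratic forms $F\in\cO_{L}[Y_{1},\dots,Y_{h}]$ with $F(w)=0$ in $H^{0}(\cC,\omega^{\otimes4})$. It is saturated, of corank at most $7g-7<3h-3$. By Lemma \ref{lem:quadrics}, the curve $Z$ is an irreducible component of the zero set of its reduction $\bar{J}$.

\emph{Step 2: moving the uniformizer.} Let $f\in\cO[X]$ be the minimal polynomial of $\varpi$, so that $\cO_{L}=\cO[X]/(f)$. Put
\[
i:=\max_{\sigma\ne1}v(\sigma\varpi-\varpi)\ge1/e,\qquad D:=\{\beta\in\bar{\cO}\mid v(\beta-\varpi)\ge i\}.
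\]
For $\beta\in D$, we have
\begin{equation}\label{eq:f}
v(f(\beta))=\sum_{\sigma}v(\beta-\sigma\varpi)\ge i+\delta>\delta.
\end{equation}
Choose $P,Q\in M_{h}(\cO[X])$ with $P(\varpi)=A$ and $Q(\varpi)=\varpi^{c}A^{-1}$, and put $B(\beta):=P(\beta)A^{-1}$. We claim:
\begin{itemize}
\item[$(*)$] If $\beta\in D$ and $B(\beta)$ has entries in $\bar{\cO}$, then its reduction $\bar{B}$ satisfies $\bar{F}(\bar{B}Y)\in\bar{J}$ for every $\bar{F}\in\bar{J}$.
\end{itemize}
Let $I$ be the module of quadratic forms over $\cO$ vanishing at $q$. It is a direct summand of the module of all quadratic forms over $\cO$. Given $F\in J$, choose a quadratic form $F_{X}$ with coefficients in $\cO[X]$ such that $F_{\varpi}=F$. By (\ref{eq:A}), the form $F_{\varpi}(P(\varpi)Y)$ vanishes at $q$. So the coefficients of $F_{X}(P(X)Y)$ modulo $I\otimes\cO[X]$ are divisible by $f$. Therefore
\[
F_{\beta}(P(\beta)Y)=F_{1}(Y)+f(\beta)F_{2}(Y),
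\]
where $F_{1}\in I\otimes\bar{\cO}$ and $F_{2}$ has coefficients in $\bar{\cO}$. Substituting $A^{-1}Y$ for $Y$ gives
\[
F_{\beta}(B(\beta)Y)=F_{1}(A^{-1}Y)+f(\beta)F_{2}(A^{-1}Y).
\]
By (\ref{eq:A}) and (\ref{eq:f}), the coefficients of the last term have valuation greater than $\delta-2c/e\ge0$. The left side is integral, so $F_{1}(A^{-1}Y)$ is integral. This form vanishes at $w$, hence belongs to $J\otimes\bar{\cO}$. Since $F_{\beta}$ and $F$ have the same reduction, $(*)$ follows.

\emph{Step 3: the reduction of $B$ is scalar.} Write $B(\varpi+T)=1+\sum_{j\ge1}B_{j}T^{j}$. Let $z$ be the least number $\ge i$ such that all entries of $B_{j}$ have valuation at least $-jz$, for every $j$. It is rational. Choose $\tau\in\bar{K}$ with $v(\tau)=z$, and let $\bar{B}(T)\in M_{h}(k[T])$ be the reduction of $B(\varpi+\tau T)$. Then $\bar{B}(0)=1$. If $z>i$, then $\bar{B}(T)$ is not constant.

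Let $\Omega\subset\mathbb{A}_{k}^{1}$ be the open neighborhood of $0$ on which $\bar{B}(T)$ is invertible. By $(*)$, the image of the map
\[
\Omega\times Z\to\PP^{h-1},\qquad(T,y)\mapsto\bar{B}(T)y
\]
lies in the zero set of $\bar{J}$. This image is irreducible and contains $Z$, so it equals $Z$ by Step 1. We obtain a family of automorphisms of $Z$, parametrized by the connected curve $\Omega$ and containing the identity. As $Z$ is birational to $C_{0}$, it has finitely many automorphisms. Hence $\bar{B}(T)$ fixes $Z$ pointwise for every $T\in\Omega$. Since $Z$ is irreducible and not contained in a hyperplane, we get
\[
\bar{B}(T)=b(T)\cdot1\qquad\text{for some }b\in k[T].
\]

\emph{Step 4: conclusion.} Suppose that $z>i$. Every $\beta\in\varpi+\tau\bar{\cO}$ then has $v(\beta)=1/e$. We have
\[
P(\beta)Q(\beta)\equiv\beta^{c}\cdot1\mod f(\beta),\qquad v(\beta^{c})=c/e<v(f(\beta)).
\]
So $P(\beta)$ is invertible over $\bar{K}$. Thus the polynomial $\det B(\varpi+\tau T)\in\bar{\cO}[T]$ has no root in $\bar{\cO}$, and its reduction $b(T)^{h}$ is constant. This is impossible, because $\bar{B}(T)$ is not constant.

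Therefore $z=i$, and $B(\beta)$ is integral with scalar reduction for every $\beta\in D$. Choose $\sigma\ne1$ with $\sigma\varpi\in D$. Then $B(\sigma\varpi)=\sigma(A)A^{-1}$. As $\sigma$ fixes $q$, equation (\ref{eq:A}) gives
\[
\sigma(w)=(\varpi/\sigma\varpi)^{a}\,B(\sigma\varpi)\,w.
\]
So $\sigma$ multiplies all the $\bar{w}_{j}$ by the same scalar. Their ratios generate $k(C_{0})$, so $\sigma$ acts trivially on $C_{0}$. This contradicts the faithfulness of the action.
\end{proof}

\begin{cor}\label{cor:curve}
For every $\cO$-lattice $\Lambda\subset H^{0}(C,\omega^{\otimes2})$, we have
\[
\bd(\Lambda,V)\ge\delta\cdot\frac{(2g-5)/3-\br(\Lambda,V)}{36+64\log_{2}e}.
\]
\end{cor}

\begin{proof}
Proposition \ref{prop:spread} and Theorem \ref{thm:rigid} give
\[
3g-3-\br(\Lambda,V)-(36+64\log_{2}e)\cdot\frac{\bd(\Lambda,V)}{\delta}\le\frac{7g-4}{3}.\qedhere
\]
\end{proof}

\section{A comparison of the discrepancy and the different}

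Let $U$ be a smooth quasi-projective variety over $k$, and let $\Gamma$ be a finite group acting on $U$, freely outside a subset of codimension at least two. We write $\Gamma_{u}$ for the stabilizer of a closed point $u$. The quotient $X:=U/\Gamma$ is normal and $\QQ$-factorial, and $K_{X}$ pulls back to $K_{U}$.

A \emph{divisor over} $X$ is a prime divisor $E$ on a normal variety $Y$ with a proper birational morphism $\mu\colon Y\to X$. Its \emph{discrepancy} $a(E)$ is its coefficient in $K_{Y}-\mu^{*}K_{X}$. The variety $X$ is \emph{terminal} if $a(E)>0$ for every exceptional $E$.

Suppose that $G=\mathrm{Gal}(L/K)$ is a subgroup of $\Gamma$ and that $\gamma\colon\Spec\cO_{L}\to U$ is $G$-equivariant. By Galois descent, $V_{\gamma}:=\gamma^{*}\Omega_{U}$ is a twisted lattice for the $K$-vector space $H_{\gamma}:=(V_{\gamma}\otimes_{\cO_{L}}L)^{G}$.

\begin{prop}\label{prop:discrepancy}
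Let $E$ be a divisor over $X$, and let $Z\subset X$ be its center. One of the following holds.
\begin{enumerate}
\item We have $a(E)\ge\codim Z-1$.
\item There are a closed point $u\in U$, a nontrivial Galois extension $L/K$ with group $G\subset\Gamma_{u}$, an equivariant morphism $\gamma\colon\Spec\cO_{L}\to U$ sending the closed point to $u$, and an $\cO$-lattice $\Lambda\subset H_{\gamma}$ such that
\[
\br(\Lambda,V_{\gamma})\le1+\log_{2}\sharp\Gamma_{u},\qquad a(E)\ge\bd(\Lambda,V_{\gamma})-\delta\cdot\br(\Lambda,V_{\gamma}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Replace $Y$ by a smooth affine open subset $S$ meeting $E$. We may assume that $E$ is smooth and defined by a function $t$. We may also assume that $S\setminus E$ maps isomorphically onto an open subset of $X$ over which $U\to X$ is a $\Gamma$-torsor.

Let $\pi\colon S'\to S$ be the normalization of $S$ in $k(U)$, and let $\varphi\colon S'\to U$ be the induced equivariant birational morphism. Choose a component $E'$ of $\pi^{-1}(E)$. Near a general closed point $s'\in E'$, the varieties $S'$ and $E'$ are smooth, $E'$ has an equation $y$, and $t$ is a unit times $y^{m}$ for some $m\ge1$. Write there
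\[
K_{S'}-\varphi^{*}K_{U}=\alpha E',\qquad K_{S'}-\pi^{*}K_{S}=\alpha'E'.
\]
Then
\begin{equation}\label{eq:a}
a(E)=(\alpha-\alpha')/m.
\end{equation}
If $\pi$ is \'etale at the generic point of $E'$, then $a(E)=\alpha$. Since $U$ is smooth, $\alpha\ge\codim Z-1$, and (1) holds. From now on we suppose that $\pi$ is not \'etale there.

We apply the theory of elementary divisors over $\cO_{S',E'}$. Since $s'$ is general, near $s'$ there are a basis $\theta_{j}$ of $\pi^{*}\Omega_{S}$ and integers $n_{1}\ge n_{2}\ge\cdots\ge0$ such that the $y^{-n_{j}}\theta_{j}$ form a basis of $\Omega_{S'}$. We have $n_{1}>0$. Put $\rho:=\sharp\{j\mid n_{j}>0\}$ and $u:=\varphi(s')$.

Let $p^{b}$ be the inseparable degree of $k(E')/k(E)$. The conormal sequence of $E'$ gives
\[
\rho=\dim(\Omega_{S'/S}\otimes k(E'))\le1+\dim\Omega_{k(E')/k(E)}\le1+b.
\]
The inertia group of $E'$ has order $mp^{b}$ \cite[I, \S7]{Se}. It fixes $s'$, so it is contained in $\Gamma_{u}$. Hence
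\begin{equation}\label{eq:rho}
\rho\le1+\log_{2}\sharp\Gamma_{u}.
\end{equation}

Next we choose an arc which detects $n_{1}$. We regard $\theta_{1}(s')$ as a nonzero cotangent vector of $S$ at $s:=\pi(s')$. Take a tangent vector $\xi$ at $s$ with $dt(\xi)=1$ and $\theta_{1}(s')(\xi)\ne0$. Take an arc $\gamma_{0}\colon\Spec\cO\to S$ with tangent vector $\xi$ along which the function $t$ pulls back to $t$.

The $\Gamma$-torsor over the generic point of $\gamma_{0}$ gives a Galois extension $L/K$ with group $G\subset\Gamma$, and an equivariant lift $\gamma'\colon\Spec\cO_{L}\to S'$. The group $\Gamma$ is transitive on $\pi^{-1}(s)$, so we may assume that the closed point maps to $s'$. Put $\gamma:=\varphi\circ\gamma'$. Then $G\subset\Gamma_{u}$, and $y$ has valuation $1/m$ along $\gamma'$.

By the choice of $\xi$, the form $\theta_{1}$ restricts along $\gamma'$ to a unit times $dt$. The form $y^{-n_{1}}\theta_{1}$ is regular on $S'$, so it restricts to an element of $\cO_{L}\,d\varpi$. Therefore
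\begin{equation}\label{eq:pole}
n_{1}/m\le v(dt/d\varpi)=\delta.
\end{equation}
In particular $L\ne K$.

Put $\Lambda:=\gamma_{0}^{*}\Omega_{S}$ and $V':=\gamma'^{*}\Omega_{S'}$. The maps $\pi$ and $\varphi$ are \'etale along the generic point of $\gamma'$. So $\Lambda$ is a lattice in $H_{\gamma}$, and both $\Lambda_{L}$ and $V_{\gamma}$ are contained in $V'$. Let $\epsilon_{i}$ be the elementary divisors of $(\Lambda,V_{\gamma})$. By (\ref{eq:a}),
\[
\sum_{i}\epsilon_{i}=|V'/V_{\gamma}|-|V'/\Lambda_{L}|=\frac{\alpha-\alpha'}{m}=a(E).
\]
The module $V_{\gamma}/(V_{\gamma}\cap\Lambda_{L})$ embeds in $V'/\Lambda_{L}$. The latter has $\rho$ generators and is killed by $y^{n_{1}}$. Thus at most $\rho$ of the $\epsilon_{i}$ are negative, and by (\ref{eq:pole}) each is at least $-\delta$. Together with (\ref{eq:rho}), this proves (2).
\end{proof}

\section{The moduli space of curves}

\subsection{Automorphisms}

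We use the following standard description of $M_{g,n}$, for $g\ge4$ (see \cite{DM}). Fix an integer $\ell\ge3$ prime to $p$. Let $U$ be a connected component of the moduli space of smooth $n$-pointed curves with a level $\ell$ structure, and let $\Gamma$ be its stabilizer in $\mathrm{GL}_{2g}(\ZZ/\ell)$. Then $U$ is a smooth quasi-projective variety with a $\Gamma$-equivariant universal curve, and $M_{g,n}=U/\Gamma$.

The stabilizer $\Gamma_{u}$ is the automorphism group of the pointed curve corresponding to $u$. The Kodaira--Spencer map identifies $\Omega_{U}$ equivariantly with the direct image of $\omega^{\otimes2}(\Sigma)$, where $\Sigma$ is the sum of the marked sections.

Stichtenoth \cite{St} proved that a curve of genus $g\ge2$ has fewer than $16g^{4}$ automorphisms unless it is a Hermitian curve. A Hermitian curve has genus $q(q-1)/2$ and $q^{3}(q^{3}+1)(q^{2}-1)<q^{8}$ automorphisms, for some power $q$ of $p$. Hence in all cases
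\begin{equation}\label{eq:aut}
\sharp\Gamma_{u}\le256g^{4}.
\end{equation}

\begin{lem}\label{lem:codim}
The locus of points of $U$ with nontrivial stabilizer has codimension at least $g-2$.
\end{lem}

\begin{proof}
Let $\sigma\ne1$ be an automorphism of the pointed curve $C_{0}$ corresponding to $u$. The codimension at $u$ of the fixed locus of $\sigma$ is at least the rank of $\sigma-1$ on the cotangent space. This space contains $H^{0}(C_{0},\omega^{\otimes2})$.

Choose general points $x_{1},\dots,x_{g-2}\in C_{0}$. The points $x_{j}$ and $\sigma x_{j}$ are distinct, and there are fewer than $2g-2$ of them. So they impose independent conditions on quadratic differentials. Choose $q_{j}$ vanishing at all of them except $\sigma x_{j}$. Then $\sigma^{*}q_{j}-q_{j}$ is nonzero at $x_{j'}$ exactly when $j'=j$. These $g-2$ differentials are linearly independent.
\end{proof}

In particular, Section 4 applies to $X=M_{g,n}$.

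\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $g\ge10^{6}$ and $n\ge0$. If $E$ is a divisor over $M_{g,n}$ centered in the locus of pointed curves with nontrivial automorphisms, then
\[
a(E)>\frac{g}{4000\log_{2}g}.
\]
Consequently $M_{g,n}$ has terminal singularities.
\end{thm}

\begin{proof}
The second assertion follows from the first, because $M_{g,n}$ is smooth outside this locus. For the first, we apply Proposition \ref{prop:discrepancy}. In case (1), Lemma \ref{lem:codim} gives $a(E)\ge g-3$, which suffices.

In case (2), we pull back the universal curve along $\gamma$. We obtain a smooth pointed curve $(\cC,\Sigma)$ over $\cO_{L}$ with a semilinear action of $G$. Its generic fiber descends to a pointed curve $C$ over $K$. The action on the special fiber is given by the inclusion $G\subset\Gamma_{u}$, so it is faithful. Thus we are in the situation of Section 3.

We have $V_{\gamma}=H^{0}(\cC,\omega^{\otimes2}(\Sigma))$. Put
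\[
H:=H^{0}(C,\omega^{\otimes2})\subset H_{\gamma},\qquad V:=V_{\gamma}\cap H_{L}=H^{0}(\cC,\omega^{\otimes2}),\qquad\Lambda':=\Lambda\cap H.
\]
Since $\Lambda'_{L}=\Lambda_{L}\cap H_{L}$, there are injections
\[
\Lambda'_{L}/(\Lambda'_{L}\cap V)\hookrightarrow\Lambda_{L}/(\Lambda_{L}\cap V_{\gamma}),\qquad V/(\Lambda'_{L}\cap V)\hookrightarrow V_{\gamma}/(\Lambda_{L}\cap V_{\gamma}).
\]
Hence $\bd(\Lambda',V)\le\bd(\Lambda,V_{\gamma})$ and $\br(\Lambda',V)\le\br(\Lambda,V_{\gamma})$.

Put $x:=\log_{2}g$. As $g\ge10^{6}$, we have $x>19.9$ and $x^{2}/g<4\cdot10^{-4}$. From (\ref{eq:aut}) and Proposition \ref{prop:discrepancy} we get
\[
\br(\Lambda,V_{\gamma})\le9+4x\le4.46x,\qquad36+64\log_{2}e\le548+256x\le284x.
\]
We also have $(2g-5)/3-4.46x\ge0.66g$. Corollary \ref{cor:curve}, applied to $\Lambda'$, and Proposition \ref{prop:discrepancy} now give
\[
a(E)\ge\delta\Bigl(\frac{0.66g}{284x}-4.46x\Bigr)\ge\delta\cdot\frac{g}{x}\Bigl(\frac{0.66}{284}-4.46\cdot4\cdot10^{-4}\Bigr)>\delta\cdot\frac{g}{2000x}.
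\]
Since $\delta\ge1/2$, the theorem follows.
\end{proof}

\begin{cor}
Let $g\ge10^{6}$, and let $Y\to M_{g,n}$ be a proper birational morphism from a normal variety. Every pluricanonical form on the smooth locus of $M_{g,n}$ extends to the smooth locus of $Y$.
\end{cor}

\begin{proof}
A section of $mK_{M_{g,n}}$ has order at least $m\cdot a(E)\ge0$ along every prime divisor $E$ of $Y$.
\end{proof}

\begin{example}
Let $p=2$. A general hyperelliptic curve has automorphism group $\ZZ/2$ \cite{Po}. By Lemma \ref{lem:codim}, the fixed locus of this group in the deformation space has codimension at least $g-2$. Fogarty \cite{Fog} showed that the quotient of a smooth variety of characteristic $p$ by $\ZZ/p$ is not Cohen--Macaulay along a fixed locus of codimension at least three. So for $g\ge10^{6}$, the variety $M_{g}$ in characteristic two is terminal but not Cohen--Macaulay.
\end{example}

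\begin{rem}\label{rem:boundary}
Our argument uses the smoothness of the curves in two ways. A nontrivial automorphism moves a general point of the curve, which is needed in Theorem \ref{thm:rigid}. Also, $\log\sharp\Gamma_{u}$ is small compared with $g$. A reducible stable curve can have exponentially many automorphisms, including some that act trivially on most components. We therefore make no claim about the singularities of $\overline{M}_{g}$ along the boundary.
\end{rem}

\end{document}
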